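\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[text={156mm,246mm},centering]{geometry}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem*{remarks*}{Remarks}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\Fp}{\overline{\mathbb{F}}_{p}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\pH}{{}^{\mathrm{p}}\mathcal{H}}
\newcommand{\Lp}{\mathcal{L}_{\psi}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
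\newcommand{\chiT}{\chi_{\mathrm{T}}}
\DeclareMathOperator{\Sing}{SS}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\FT}{FT}

\title{Optimal Betti number bounds for varieties and exponential sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V\subset\A^n$ be cut out by $r$ polynomials of degree at most $d$, in any characteristic. We prove that its total compactly supported $\ell$-adic Betti number is at most $b_{n,r}(d+1)^n$, where $b_{n,r}=\max_{j\le r}\binom{n-1}{j-1}$. Nothing is assumed about the dimension or the singularities of $V$, and the constant $b_{n,r}$ is optimal. This answers a question of Wan and Zhang. We also find the optimal constant for exponential sums. Both bounds come from an inequality of LYM type, which we prove by combining perverse sheaves with a dimension count in Dwork cohomology.
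\end{abstract}

\maketitle

\section{Introduction}

This paper determines how large the cohomology of an affine variety can be when only the number and the degrees of its equations are known. Such bounds control the error terms in point counting over finite fields and the total degrees of zeta and L-functions, so their constants matter.

Wan and Zhang \cite{WZ} found the order of growth in the degree. They also found the leading constant for complete intersections, and asked for it in general. We answer their question for varieties (Theorem~\ref{thm:main}) and for exponential sums (Theorem~\ref{thm:exp}), for any number of equations.

\subsection{Betti numbers of affine varieties}

Let $k$ be an algebraically closed field and $\ell$ a prime invertible in $k$. For a variety $V$ over $k$ put
\[
B_c(V,\ell)=\sum_i\dim\HH^i_c(V;\Ql),\qquad B(V,\ell)=\sum_i\dim\HH^i(V;\Ql).
\]
Let $B_c(n,r;d)$ be the supremum of $B_c(V,\ell)$ over all $k$, all $\ell$, and all $V\subset\A^n_k$ defined by $r$ polynomials of degree at most $d$. Set
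\[
b_{n,r}=\max_{1\le j\le r}\binom{n-1}{j-1}=\binom{n-1}{\min\{r-1,\lfloor (n-1)/2\rfloor\}}.
\]

\begin{theorem}[See \S\ref{sec:proofs}]\label{thm:main}
For all positive integers $n,r,d$,
\[
b_{n,r}(d-1)^n\le B_c(n,r;d)\le b_{n,r}(d+1)^n .
\]
In particular $B_c(n,r;d)=b_{n,r}d^n+O_n(d^{n-1})$.
\end{theorem}

Katz \cite{Katz} proved $B_c(n,r;d)\le 6\cdot2^r(rd+3)^{n+1}$. The best general bound known to us before Theorem~\ref{thm:main} is \cite[Theorem 1.1.2]{WZ}:
\[
B_c(n,r;d)\le 3^r\binom{n+r-1}{r-1}(2d+1)^n .
\]
Under the extra hypothesis $\dim V=n-r$, the supremum lies between $\binom{n-1}{r-1}(d-1)^n$ and $\binom{n-1}{r-1}(d+1)^n$ \cite[Theorem 1.2.2]{WZ}, and our lower bound is taken from there. The asymptotic formula in Theorem~\ref{thm:main} is \cite[Question 1.2.1]{WZ} when $r\le(n+1)/2$. For larger $r$ it is the formula proposed just after that question.

A variety that is not a complete intersection can have Betti numbers of order $d^n$ in several degrees. The reason for Theorem~\ref{thm:main} is that these numbers constrain one another.

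\begin{theorem}[See \S\ref{sec:proofs}]\label{thm:lym}
Let $V\subset\A^n_k$ be defined by any number of polynomials of degree at most $d$. Then $\dim\HH^i_c(V;\Ql)=O_n(d^{n-1})$ for $i\ge n$, and
\[
\sum_{j=1}^{n}\frac{\dim\HH^{n-j}_c(V;\Ql)}{\binom{n-1}{j-1}}\le d^n+O_n(d^{n-1}).
\]
\end{theorem}

For a general complete intersection of $j$ hypersurfaces of degree $d$, the $j$th term alone is asymptotic to $d^n$. So every weight is optimal. The two theorems are related as the Lubell--Yamamoto--Meshalkin (LYM) inequality is to Sperner's theorem.

\begin{corollary}\label{cor:other}
\begin{enumerate}
\item If $X\subsetneq\PP^n_k$ is defined by $r$ forms of degree at most $d$, then $B(X,\ell)\le\sum_{m=1}^n b_{m,r}d^m$.
\item If $V\subset\A^n_k$ is defined by $r$ polynomials of degree at most $d$, then $B(V,\ell)\le b_{n,r}d^n+O_n(d^{n-1})$.
\end{enumerate}
\end{corollary}

\begin{remarks*}
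(a) Smooth complete intersections show that both leading constants in Corollary~\ref{cor:other} are optimal. The previous bound in (ii) was Zhang's $2r^r(rd+3)^n$ \cite{Zhang}.

(b) Since $b_{n,r}\le2^{n-1}$, any number of equations gives $B_c(V,\ell)\le 2^{n-1}(d+1)^n$. The corresponding bound in \cite{WZ} is $3(24d+12)^n$.

(c) Pan, Zhang and Zhang \cite{PZZ} bound the Betti numbers of a hypersurface in a fixed singular variety, sharply if that variety is a local complete intersection. Like them, we pass to the perverse cohomology of the constant sheaf. Their results allow $\mathbb F_\ell$-coefficients, whereas our proof needs coefficients of characteristic zero.
\end{remarks*}

\subsection{Betti numbers of exponential sums}

Let $\psi$ be a nontrivial additive character of $\mathbb F_p$, and let $\Lp(f)$ be the Artin--Schreier sheaf of a function $f$. Let $E_c(n,r;d)$ be the supremum of $\sum_i\dim\HH^i_c(V;\Lp(f))$ over all $p\ne\ell$ and $\psi$, all $V\subset\A^n_{\Fp}$ defined by $r$ polynomials of degree at most $d$, and all $f$ of degree at most $d$. Wan and Zhang proved $E_c(n,r;d)\le3^r\binom{n+r}{r}(2d+1)^n$, and asked whether $E_c(n,r;d)/d^n$ has a limit and what it is \cite[\S1.3]{WZ}.

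\begin{theorem}[See \S\ref{sec:exp}]\label{thm:exp}
Let $s=\min\{r,\lfloor n/2\rfloor\}$. For $d\ge2$,
\[
\binom ns(d-1)^n\le E_c(n,r;d)\le\binom ns\frac{(d+2)^{n+1}}{d-1}.
\]
In particular $E_c(n,r;d)=\binom ns d^n+O_n(d^{n-1})$.
\end{theorem}

\subsection{The method}

Let $X_j$ be cut out by $j$ general elements of the ideal of $V$. Up to lower order terms, $\HH^{n-j-1}_c(X_{j+1})$ is a subspace of $\HH^{n-j}_c(X_j\setminus X_{j+1})$. Now move $X_j$ in the $j$-dimensional family with base locus $X_{j+1}$. The subspace stays constant. Our main step (Theorem~\ref{thm:constant}) shows that the constant part occupies at most the proportion $1-j/n$ of the cohomology, up to an error that can be removed. Summing over $j$ gives Theorem~\ref{thm:lym}.

The main step is $p$-adic. Equality of $\ell$-adic and rigid Betti numbers is not known, and we do not use it. We only compare Euler characteristics and Jordan--H\"older constituents.

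Several ideas are borrowed. Measuring a module by the growth of a filtration goes back to Bernstein \cite{Ber}, and in Dwork theory to Bombieri and Adolphson--Sperber (see \cite{AS}). The ratio $j/n$ comes from the local LYM inequality for monomials, a relative of Green's restriction theorem \cite{Green}. Bounding breaks through a more ramified twist follows Hu and Teyssier \cite{HT}.

\subsection*{Organization}
Section~\ref{sec:prelim} lists the results we quote. Section~\ref{sec:transverse} bounds the ramification of Artin--Schreier cohomology in families. Section~\ref{sec:padic} contains the $p$-adic argument, and \S\ref{sec:bounds} proves the statements above.

\section{Notation, conventions, and recapitulations}\label{sec:prelim}

By spreading out and generic base change, it suffices to prove our theorems over $k=\Fp$ with $p\ne\ell$. We work over this field from now on. ``General'' means in a suitable dense open subset.

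\subsection{Perverse sheaves}

We use the following facts \cite[Lemmas 2.1.1, 2.3.3 and 3.1]{WZ}.
\begin{enumerate}[label=(P\arabic*)]
\item If $Z\subset\PP^n$ is defined by $j$ equations, then $\pH^i(\overline{\mathbb Q}_{\ell,Z})=0$ for $i<n-j$. By Artin vanishing, $\HH^i_c(Z\cap\A^n;\mathcal L)=0$ for $i<n-j$ and $\mathcal L$ lisse.
\item If $\cF$ is perverse on $\A^n$ and $L$ is a general hyperplane, then the Gysin map $\HH^{i-2}_c(L;\cF)(-1)\to\HH^i_c(\A^n;\cF)$ is surjective for $i=1$ and bijective for $i\ge2$.
\item If $\cF$ is perverse on $\A^n$ and $h$ is a polynomial, then for general $\lambda\in k$ we have $\dim\HH^0_c(\A^n;\cF)\le\dim\HH^0_c(\A^n;\cF\otimes\Lp(\lambda h))$.
\end{enumerate}

Let $\cF$ be a perverse sheaf on $\PP^n$ whose support is not all of $\PP^n$. Take a general flag $\PP^0\subset\dots\subset\PP^n$ and put $\cF_m=\cF|_{\PP^m}[m-n]$. These sheaves are perverse, and $\cF_0=0$. Write
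\[
h^i_m(\cF)=\dim\HH^i_c(\PP^m\setminus\PP^{m-1};\cF_m),\qquad \chi_m=\sum_i(-1)^ih^i_m ,
\]
with $h^i_m=0$ for $m\le0$. Let $\chiT(\cF)$ be the Euler characteristic of $\cF$ on the complement of $n+1$ general hyperplanes. The next lemma is a form of Katz's Euler characteristic method \cite{Katz}.

\begin{lemma}\label{lem:katz}
We have $h^i_m=0$ for $i<0$ and $h^i_m\le h^0_{m-i}$ for $i\ge0$. Moreover, for a constant $C_n$ depending only on $n$,
\[
\sum_ih^i_n\le\sum_mh^0_m\le\chiT(\cF)\le C_n\sum_mh^0_m,\qquad
\sum_i\dim\HH^i(\PP^n;\cF)\le\sum_{m=1}^n\chiT(\cF_m).
\]
\end{lemma}

\begin{proof}
The vanishing is Artin's theorem. By (P2), $h^1_m\le h^0_{m-1}$ and $h^i_m=h^{i-1}_{m-1}$ for $i\ge2$. Hence $h^i_m\le h^0_{m-i}$ and $h^0_m\le\chi_m+\chi_{m-1}$.

Let $E(s,m)$ be the Euler characteristic of $\cF_m$ on the complement of $s$ general hyperplanes. Then $E(1,m)=\chi_m$ and $E(s+1,m)=E(s,m)+E(s,m-1)$. Therefore
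\[
\chiT(\cF)=\sum_{i=0}^{n-1}\binom{n-1}{i}(\chi_{n-i}+\chi_{n-i-1}).
\]
This gives the first chain of inequalities. For the last inequality, stratify $\PP^n$ by the flag and apply that chain to each $\cF_m$.
\end{proof}

\subsection{Singular support}

A complex $\cN$ on a smooth variety $X$ has a singular support $\Sing(\cN)\subset T^*X$, a closed conical subset of dimension at most $\dim X$ (\cite{Bei}; see \cite{Bar} for $\Ql$-coefficients). We add the zero section to it. A map $h\colon W\to X$ of smooth varieties is \emph{transversal} if $h^*$ kills no nonzero covector in $\Sing(\cN)$. A map $g\colon X\to Y$ is \emph{transversal} if $g^*$ sends no nonzero covector into $\Sing(\cN)$. Both conditions are open and \'etale local.
\begin{enumerate}[label=(S\arabic*)]
\item If $h$ is transversal, then $\Sing(h^*\cN)\subset h^*\Sing(\cN)$, and $h^!\cN$ equals $h^*\cN$ up to the twist and shift given by the relative dimension \cite{Bei}, \cite[\S8]{Saito}.
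\item If $f$ is proper, every nonzero covector in $\Sing(Rf_*\cN)$ pulls back into $\Sing(\cN)$ at some point of the fiber \cite{Bei}.
\item If $(g,b)\colon X\to Y\times B$ is transversal, then $\cN\otimes g^*\mathcal G$ is locally acyclic over $B$ for every complex $\mathcal G$ on $Y$. This follows from the definition of $\Sing$ and \cite[Th.\ finitude, Appendice, 2.7]{SGA}.
\item Let $C\subset T^*X$ be closed and conical with $\dim C\le\dim X$. General sections $g_1,\dots,g_m$ of very ample line bundles define a smooth subvariety whose conormal bundle contains no nonzero covector of $C$.
\end{enumerate}
To see (S4), add the zero section to $C$. The pairs consisting of $\eta\in C$ and $[\lambda]\in\PP^{m-1}$ form a set of dimension $\dim X+m-1$. The conditions $g_i=0$ and $\sum\lambda_i\,dg_i=\eta$ at the base point of $\eta$ have codimension $\dim X+m$.

\subsection{Isocrystals}

Let $K$ be a finite extension of $\mathbb Q_p$ containing $\pi$ with $\pi^{p-1}=-p$. We enlarge $K$ and its residue field $\mathbb F_q$ whenever needed. All $F$-isocrystals are overconvergent. We identify the algebraic numbers in $\overline{\mathbb Q}_p$ and in $\Ql$. Lisse sheaves or $F$-isocrystals on a smooth $\mathbb F_q$-variety are \emph{companions} if they have the same algebraic Frobenius polynomials at all closed points.
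\begin{enumerate}[label=(I\arabic*)]
\item An irreducible $F$-isocrystal with algebraic Frobenius polynomials has an irreducible $\ell$-adic companion. Companions in the same category have the same semisimplification \cite{AE}, \cite[\S3]{K22}. If a semisimple $F$-isocrystal on a dense open $U\subset X$ is a companion of $\cH|_U$, with $\cH$ lisse and algebraic on $X$, then it extends to a companion of $\cH$ \cite[Corollary 3.3.3]{K22}.
\item An $F$-isocrystal on $\mathbb G_{\mathrm m}$ has breaks at $u=0$, with sum $\Sw_0$. The highest break is $b$ if $\nabla_u$ has spectral norm $|\pi|\rho^{-b-1}$ on $|u|=\rho$ for $\rho<1$ close to $1$. The formula $\chi=-\Sw_0-\Sw_\infty$ holds \cite[\S4]{K06}. So companions on $\mathbb G_{\mathrm m}$ have the same $\Sw_0$: twist both by the Artin--Schreier object of $u^M$, with $M$ large and prime to $p$, and compare the degrees of the L-functions.
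\item Restrict an $F$-isocrystal on $\A^m\times\mathbb G_{\mathrm m}$ to the product of the closed unit polydisc and an annulus $\rho_0\le|u|<1$. If the highest break of $\nabla_u$ is at most $b$ over every rigid point of the polydisc, then it is at most $b$ over the Gauss point \cite[\S2]{Shiho}. (After finitely many Frobenius antecedents, the radii at two values of $|u|$ are determined by the norms of finitely many functions. These norms survive a general specialization, and two radii determine the break by convexity.)
\item Consider a finite differential module over the completion of $L(t)$ for the unit Gauss norm, where $L\supset K$ is a complete field. It is the direct sum of a part on which $\nabla_t$ has spectral norm $|\pi|$ and a part with no such nonzero subquotient \cite[Theorem 10.6.2]{K10}.
\end{enumerate}

\section{Artin--Schreier cohomology of transverse families}\label{sec:transverse}

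\subsection{Lisseness and ramification}

Fix an integer $e\ge3$ prime to $p$. Let $x_0$ be a linear form and $P$ a form of degree $e$ on $\PP^n$. Put $H=\{x_0=0\}$, and assume that $H\cap\{P=0\}$ is smooth of codimension two or empty. We regard $P$ also as a polynomial on $\A^n=\PP^n\setminus H$.

Let $S$ be smooth and let $\cN$ be a complex on $\PP^n\times S$. We call $(x_0,P)$ \emph{transverse to} $\cN$ if $\Sing(\cN)$ contains no nonzero covector whose $\PP^n$-component is conormal to $\PP^n$, to $H$, or to $H\cap\{P=0\}$. Let $\FT(\cN)$ be the direct image with compact supports, along $x\in\A^n$, of $\cN\otimes\Lp(P(x)+\xi\cdot x)$. It is a complex on $\A^n_\xi\times S$.

\begin{proposition}\label{prop:transverse}
Suppose that $(x_0,P)$ is transverse to $\cN$.
\begin{enumerate}
\item The cohomology sheaves of $\FT(\cN)$ are lisse. If $\cN$ is perverse, then $\FT(\cN)=\cH[\dim S]$ for a lisse sheaf $\cH$.
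\item Suppose that $\cN$ is perverse and $S=\A^j$, and let $c$ be the rank of $\cH$. For every curve $\gamma(u)=(u^{2-e}\xi_0,\ t_0+ut_1)$ and every $\mu\in k^\times$,
\begin{equation}\label{eq:swan}
\Sw_0\bigl(\gamma^*\cH\otimes\Lp(\mu u^{-e})\bigr)=ec .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Near a point of $H$ we dehomogenize by a linear form that does not vanish there. All twisted sheaves are extended by zero across the poles of the phase.

(i) We show that the twisted complex on $\PP^n\times\A^n\times S$ is locally acyclic over $\A^n\times S$. Off $H$ this follows from (S3). Near $H$ the phase is $v/x_0^e$ with $v=P+x_0^{e-1}\xi\cdot x$. At a point of $H$ where $v\ne0$, it equals $z^{-e}$ for the \'etale local function $z=x_0v^{-1/e}$, and $dz$ is conormal to $H$. At a point of $H$ where $v=0$, we have $dv=dP$. Thus $z$, respectively $(x_0,v)$, together with the projection to $\A^n\times S$, is transversal, and (S3) applies.

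Since $\PP^n$ is proper, $\FT(\cN)$ has lisse cohomology. The second claim follows because the Fourier transform $\FT[n]$ preserves perversity.

(ii) Pull $\cN$ back to $\PP^n\times\A^1_u$ along $u\mapsto t_0+ut_1$. By (S1), $(x_0,P)$ stays transverse. Let $\beta\colon W\to\PP^n\times\A^1_u$ be the blow-up of $x_0=u=0$. Locally it is the base change, along the smooth map $(x_0,u)$, of the blow-up of the plane. A covector killed by $\beta^*$ is a combination of $dx_0$ and $du$. So $\beta$ is transversal, and $\Sing(\beta^*\cN)\subset\beta^*\Sing(\cN)$.

Let $z_1,z_2$ be coordinates on a chart of the blown-up plane. If $\beta^*\eta$ is a combination of $dz_1,dz_2$ (and $dP$), then $\eta$ is a combination of $dx_0,du$ (and $dP$), as one sees by restricting to a fiber of $(z_1,z_2)$. Hence, for $\beta^*\cN$ along the exceptional divisor:
\begin{enumerate}[label=(\alph*)]
\item $(z_1,z_2)$ is transversal;
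\item $(z_1,z_2,P)$ is transversal where $P=0$;
\item every covector in the singular support vanishes on the fibers of $\beta$.
\end{enumerate}

Put $l=\xi_0\cdot x$, and consider on $W\times\A^1_\lambda$ the phase
\[
h=\mu u^{-e}+\lambda u^{2-e}\,l/x_0+P/x_0^e .
\]
We claim that $\beta^*\cN\otimes\Lp(h)$ is locally acyclic over $\A^1_\lambda$ along $u=0$. By (S3), it suffices to express $h$ locally through functions that form a transversal map for fixed $\lambda$.

Off $H$, the phase is $u^{-e}$ times a unit, and an $e$th root of the unit can be absorbed into $u$. In the chart $u=x_0\omega$,
\[
h=(x_0\omega)^{-e}(\mu+\lambda x_0\omega^2l+\omega^eP).
\]
Here we need only the points $x_0=\omega=0$. There the bracket is a unit, which we absorb into $\omega$, and (a) applies. In the chart $x_0=u\omega$,
\[
h=(u\omega)^{-e}v,\qquad v=\mu\omega^e+\lambda u\omega^{e-1}l+P .
\]
At a point with $u=0$ there are three cases.
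\begin{itemize}
\item If $v\ne0$, absorb $v$ into $u$ and use (a).
\item If $v=\omega=0$, then $P=0$ and $dv=dP$, so $(u,\omega,v)$ is transversal by (b).
\item If $v=0$ and $\omega\ne0$, then $h=v'/u^e$ with $v'=v/\omega^e$. The derivative of $v'$ along the fiber of $\beta$ is $e\mu/\omega\ne0$. So $(u,v')$ is transversal by (c) and (a).
\end{itemize}
This proves the claim.

Push forward to the $(u,\lambda)$-plane. The extension by zero of
\[
\cH(\lambda u^{2-e}\xi_0,\ t_0+ut_1)\otimes\Lp(\mu u^{-e})
\]
is then locally acyclic over $\A^1_\lambda$ along $u=0$. The Deligne--Laumon formula \cite[Th\'eor\`eme 5.1.1]{La1} expresses the jump of the Swan conductor as the dimension of the vanishing cycles. So $\Sw_0$ is independent of $\lambda$. For $\lambda=0$ the first factor is lisse at $u=0$, and $\Sw_0=ec$.
\end{proof}

\subsection{Twisted Betti numbers}

Let $S$ be a point. By (S4), a general $(x_0,P)$ is transverse to any given finite set of complexes. For a perverse sheaf $\cF$ on $\PP^n$, Proposition~\ref{prop:transverse}(i) shows that $\HH^*_c(\A^n;\cF\otimes\Lp(P))$ lies in degree $0$. Denote its dimension, for general $(x_0,P)$, by $\tw(\cF)$. It follows that for any complex $\mathcal K$,
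\begin{equation}\label{eq:tw}
\dim\HH^i_c(\A^n;\mathcal K\otimes\Lp(P))=\tw(\pH^i\mathcal K).
\end{equation}
By (P3) we also have $h^0_m(\cF)\le\tw(\cF_m)$.

\section{The constant part of a family}\label{sec:padic}

\subsection{Statement}

Let $Y=\{f\ne0\}\subset\A^n$ be a nonempty principal open set, $\phi\colon Y\to\A^j$ a morphism, and $P$ a polynomial, all defined over $\mathbb F_q$. Fix $e\ge3$ prime to $p$ and put
\[
\sigma=\frac{e+1}{e-2}.
\]

\begin{theorem}\label{thm:constant}
Suppose that the direct image complex on $\A^n_\xi\times\A^j_t$ with stalks
\[
R\Gamma_c\bigl(\phi^{-1}(t);\Lp(P(x)+\xi\cdot x)\bigr)
\]
is a lisse sheaf $\cH$ of rank $c$ placed in degree $n-j$, and that $\cH$ satisfies \eqref{eq:swan} for all $\gamma$ and $\mu$. Suppose that $\cH$ contains, over $\mathbb F_q$, an external product $\mathcal A\boxtimes\mathcal B$ of lisse sheaves, and that this product has rank $a$. Then
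\[
c-a\ge\frac{j}{n\sigma}\,c .
\]
\end{theorem}

The proof occupies the rest of the section. We describe one $p$-adic module in two ways. In the first, it consists of power series in $y_1,\dots,y_j$, and multiplication by monomials in $y$ must enlarge every subspace by a definite factor. In the second, it is free of rank $c$ over a ring of power series in $\xi$ and $t$, and $y$ acts as the connection in $t$. That connection causes no growth on the constant part, so the constant part cannot be too large.

\subsection{The Dwork module}

Lift $f,\phi,P$ to $\mathcal O_K$ and put $F=P(x)+\sum_iy_i\phi_i(x)$. Let
\[
\cM=K\langle x,1/f,y\rangle^\dagger,\qquad \mathcal R=K\langle\xi,t\rangle^\dagger .
\]
The commuting operators
\[
\xi_b=-\Bigl(\frac1\pi\frac{\partial}{\partial x_b}+\frac{\partial F}{\partial x_b}\Bigr),\qquad
t_i=\frac1\pi\frac{\partial}{\partial y_i}+\phi_i
\]
make $\cM$ an $\mathcal R$-module. It has the integrable connection $\nabla_{\xi_b}=\pi x_b$, $\nabla_{t_i}=-\pi y_i$. Note that $\xi_b$ raises the degree in $y$ by at most one, and $t_i$ does not raise it.

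\begin{lemma}\label{lem:free}
The $\mathcal R$-module $\cM$ is free of rank $c$. With its connection it underlies an $F$-isocrystal $\cE$ on $\A^{n+j}$ whose dual is a companion of $\cH$.
\end{lemma}

\begin{proof}
We use overholonomic arithmetic $\mathcal D$-modules with Frobenius structure. They include the $F$-isocrystals, are stable under the six operations, and satisfy base change. They have finite length, and the simple ones are intermediate extensions of irreducible $F$-isocrystals \cite{CT}, \cite[\S1]{AC}.

The Dwork isocrystal $d+\pi\,dF$ on $Y\times\A^j$ has a direct image on $\A^{n+j}$, whose module of global sections is $\cM$. Let $\cE$ be its geometric Fourier transform with kernel $\xi\cdot x-t\cdot y$. By Noot-Huyghe's comparison of the geometric and naive Fourier transforms \cite[Th\'eor\`eme 5.3.1]{NH}, $\cE$ is a single module up to shift, and its global sections are $\cM$ with the structure displayed above.

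By base change, the fiber of $\cE$ at a closed point $(\xi,t)$ is the rigid cohomology of $Y\times\A^j$ twisted by $F+\xi\cdot x-t\cdot y$. Choose $\pi$ so that Dwork's character is $\psi^{-1}$. By duality and the trace formula, the dual fiber computes the exponential sums of this phase for $\psi$. Summing over $y$ turns these sums into the traces of $\cH$, up to sign and a constant twist. We draw two conclusions.
\begin{enumerate}[label=(\alph*)]
\item On a dense open set where $\cE$ is an $F$-isocrystal, its dual is a companion of $\cH$ after a constant twist.
\item The Euler characteristic of the fiber is the same at all closed points, since it is determined by the degree of the L-function.
\end{enumerate}
By (a) and (I1), every constituent of $\cE$ with full support is an $F$-isocrystal on all of $\A^{n+j}$. By (b), the remaining constituents contribute a total of zero to the Euler characteristic of every fiber. If there were any, their contributions at a general point of a maximal support would have the same sign and would not all vanish. So there are none.

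Thus $\cE$ is an $F$-isocrystal, and $\cM$ is finite projective over $\mathcal R$. Such modules are free \cite[Theorem 6.7]{K04}.
\end{proof}

For $\rho>1$ in $p^{\mathbb Q}$, give $A_\rho=K\langle x/\rho,z/\rho\rangle/(zf-1)$ its residue norm, and let $|\cdot|_\rho$ be the Gauss norm on $\cM(\rho)=A_\rho\langle y/\rho\rangle$. Then $\cM$ is the union of the Banach spaces $\cM(\rho)$. Fix a basis $m_1,\dots,m_c$ of $\cM$ over $\mathcal R$. For $v=\sum Q_\nu m_\nu$, let $\|v\|_{R,S}$ be the largest Gauss norm of the $Q_\nu$, taken with $|\xi_b|=R$ and $|t_i|=S$.

\begin{lemma}\label{lem:norms}
Let $\delta>0$. For every $\rho$ close enough to $1$ there is a constant $C$ such that
\[
C^{-1}\|v\|_{1,1}\le|v|_\rho\le C\|v\|_{p^\delta,p^\delta}.
\]
The basis can be chosen in $K[x,1/f,y]$.
\end{lemma}

\begin{proof}
Up to sign, $\xi^\alpha t^\gamma$ is $\alpha!\,\gamma!\,\pi^{-|\alpha|-|\gamma|}$ times a divided power of the connection $d+\pi\,dF$. The absolute value of this factor grows at most polynomially. The connection is overconvergent, so $|\xi^\alpha t^\gamma m_\nu|_\rho\le Cp^{\delta(|\alpha|+|\gamma|)}$ for $\rho$ close to $1$. This is the second inequality.

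For $R>1$, the pairs $(v,Q)\in\cM(\rho)\times K\langle\xi/R,t/R\rangle^c$ with $v=\sum Q_\nu m_\nu$ form a Banach space. Indeed, by the second inequality the equation is a closed condition in some $\cM(\rho')$. As $R\to1$, the projections of these spaces cover $\cM(\rho)$. By the Baire and open mapping theorems, one of the projections is onto and has a bounded inverse. This gives the first inequality.

Finally, $K[x,1/f,y]$ is dense in $\cM(\rho)$. A matrix over $\mathcal R$ at $\|\cdot\|_{1,1}$-distance less than $1$ from the identity is invertible. So the basis can be perturbed into $K[x,1/f,y]$.
\end{proof}

We fix such a basis from now on.

\subsection{Spectral norms}

Let $L_R$ be the completion of $K(\xi,t)$ for the Gauss norm with $|\xi_b|=R$ and $|t_i|=1$. For $R>1$ close to $1$, the connection extends to $\cM_R=\bigoplus_\nu L_Rm_\nu$, which we norm by $\|\cdot\|_{R,1}$.

\begin{lemma}\label{lem:radii}
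For all $R>1$ close enough to $1$, the following hold.
\begin{enumerate}
\item Each $y_i$ has spectral norm at most $R^\sigma$ on $\cM_R$.
\item There is an $L_R$-linear decomposition $\cM_R=\cM'_R\oplus\cM''_R$, stable under all the $y_i$, such that $\dim\cM'_R\ge a$ and each $y_i$ has spectral norm at most $1$ on $\cM'_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\gamma$ be a curve as in \eqref{eq:swan}, and let $b_1,\dots,b_c$ be the breaks of $\gamma^*\cE^\vee$ at $u=0$. Twist by the Dwork isocrystal of $\mu u^{-e}$. For all but finitely many $\mu$, the twist has Swan conductor $\sum\max(b_\nu,e)$, because an absolutely irreducible piece of break $e$ can have its break lowered by at most one value of $\mu$. By (I2) and \eqref{eq:swan}, this sum is $ec$. So all $b_\nu\le e$, and the same holds for $\gamma^*\cE$.

Now fix $t_1$ and let $(\xi_0,t_0)$ vary. By (I3), the highest break over the Gauss point of the $(\xi_0,t_0)$-polydisc is at most $e$. At radius $|u|=\rho$, this Gauss point gives the completion of $K(\xi,t,u)$ with $|\xi_b|=R=\rho^{2-e}$, $|t_i|=1$ and $|u|=\rho$. In these coordinates, differentiation along the curves is
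\[
D_{t_1}=\partial_u+(2-e)u^{-1}\sum_b\xi_b\partial_{\xi_b}+t_1\cdot\partial_t .
\]
So the connection along $D_{t_1}$ has spectral norm at most $|\pi|\rho^{-e-1}=|\pi|R^\sigma$ for $\rho$ close to $1$. Apply this with $t_1=0$ and with $t_1$ the $i$th unit vector. The two operators commute, and their difference is $\nabla_{t_i}=-\pi y_i$. This proves (i).

(ii) By (I1), some direct sum $\mathcal G$ of constituents of $\cE^\vee$ is a companion of $\mathcal A\boxtimes\mathcal B$. Then
\[
\mathcal G\otimes\mathcal G_{(0,0)}\qquad\text{and}\qquad\mathcal G|_{\A^n\times0}\boxtimes\mathcal G|_{0\times\A^j}
\]
are companions, so they have the same semisimplification. On an external product of isocrystals, $\nabla_{t_i}$ has spectral norm $|\pi|$ at $|t|=1$, by the convergence of the second factor. Hence $\cM_R$ has subquotients of total dimension $a$ on which every $y_i$ has spectral norm $1$.

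For each $i$, decompose $\cM_R$ by (I4) with respect to $\nabla_{t_i}$. Any other $\nabla_{t_{i'}}$ induces maps between the two summands that are linear and commute with $\nabla_{t_i}$. These maps are therefore zero. So the $j$ decompositions are stable under all the $y_i$ and are compatible with one another. Take for $\cM'_R$ the intersection of their first summands.
\end{proof}

\subsection{The dimension count}

We need the local LYM inequality for monomials.

\begin{lemma}\label{lem:shadow}
Let $A$ be a vector space over a field, and let $W\subset A[y_1,\dots,y_j]$ be a finite-dimensional subspace of polynomials of degree at most $N$. Then
\[
\dim\sum_{|\beta|\le s}y^\beta W\ \ge\ \binom{N+s+j}{j}\binom{N+j}{j}^{-1}\dim W .
\]
\end{lemma}

\begin{proof}
Choose an ordered basis of $A$ and pass to leading monomials. This reduces us to a set $\Sigma$ of monomials in $y$. Homogenize them to degree $N$ in $y_0,\dots,y_j$, and let $\Sigma'$ be the set of their products with a variable. Give the edge $y^\beta\to y_iy^\beta$ the weight $\beta_i+1$. The weight leaving each element of $\Sigma$ is $N+j+1$, and the weight entering each element of $\Sigma'$ is at most $N+1$. So $|\Sigma'|\ge\frac{N+j+1}{N+1}|\Sigma|$. Iterate $s$ times.
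\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
Fix $R_0>1$ such that the matrices of the $y_i$ converge on the polydisc of radius $R_0$ and Lemma~\ref{lem:radii} holds for $1<R\le R_0$. Choose $C_0\ge1$ such that each $y_i$ has operator norm at most $R_0^{C_0-1}$ for $\|\cdot\|_{R_0,R_0}$.

Fix $0<\epsilon<1$, an integer $M\ge1$, and $1<R<R_0$. Next take $\delta>0$ small and $\rho$ as in Lemma~\ref{lem:norms}. All radii are chosen in $|K^\times|$, after enlarging $K$. Finally let $N\to\infty$. We write $A\lesssim B$ if $A\le p^{C\delta N}B$ for all large $N$, with $C$ independent of $\delta$ and $N$.

\smallskip\noindent\emph{Step 1: a large space.}
Let $W$ be the $K$-span of the elements $\xi^\alpha t^\gamma m_\nu$ with $|\alpha|\le N$ and $|\gamma|\le MN$. Its elements are polynomials in $y$ of degree at most $N+O(1)$. Choose $\varpi\in K$ with $|\varpi|=\rho$. The unit ball of $\cM(\rho)$ reduces to $\overline A[y/\varpi]$, where $\overline A$ is the reduction of the unit ball of $A_\rho$. The space $W$ reduces to a subspace of the same dimension.

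Apply Lemma~\ref{lem:shadow} to this reduction and lift. We obtain a $|\cdot|_\rho$-orthonormal family of elements $(y/\varpi)^\beta w$, with $|\beta|\le\epsilon N$, $w\in W$ and $|w|_\rho=1$, whose span $Z$ satisfies
\begin{equation}\label{eq:large}
\dim Z\ge\bigl((1+\epsilon)^j+o(1)\bigr)\,c\,\frac{N^n}{n!}\frac{(MN)^j}{j!}.
\end{equation}

\smallskip\noindent\emph{Step 2: estimates.}
Let $\mathrm{pr}$ be the projection of $\cM_R$ onto $\cM'_R$. Every $v\in Z$ with $|v|_\rho=1$ satisfies
\begin{equation}\label{eq:est}
\begin{aligned}
\|v\|_{R_0,1}&\lesssim R_0^{(1+\sigma\epsilon)N}, &\qquad \|\mathrm{pr}\,v\|_{R,1}&\lesssim R^N,\\
\|v\|_{R_0,R_0}&\lesssim R_0^{(M+C_0)N}, & 1&\lesssim\|v\|_{1,1}.
\end{aligned}
\end{equation}
By orthonormality it is enough to check the first three estimates for $v=(y/\varpi)^\beta w$. Lemma~\ref{lem:norms} bounds the coefficients of $w$ by a constant independent of $N$. The three estimates then follow, in order, from Lemma~\ref{lem:radii}(i), Lemma~\ref{lem:radii}(ii), and the choice of $C_0$.

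For the fourth, put $\theta=\delta\log p/\log R_0$. Lemma~\ref{lem:norms} and the logarithmic convexity of Gauss norms give
\[
1\le C\|v\|_{p^\delta,p^\delta}\le C\|v\|_{1,1}^{1-\theta}\,\|v\|_{R_0,R_0}^{\theta},
\]
and we apply the third estimate.

\smallskip\noindent\emph{Step 3: an upper bound for $\dim Z$.}
Put $\tau=\log R_0/\log(R_0/R)$ and
\[
N_1=(1+\sqrt\delta)N,\qquad N_2=(1+\sigma\epsilon\tau+\sqrt\delta)N,\qquad N_3=(M+C_0+1)N.
\]
Choose a basis of $Z$ that is orthogonal for both $\|\cdot\|_{1,1}$ and $\|\cdot\|_{R,1}$. It splits $Z$ as $Z'\oplus Z''$, where $\|v\|_{R,1}\le R^{N_1}\|v\|_{1,1}$ on $Z'$ and $\|v\|_{R,1}>R^{N_1}\|v\|_{1,1}$ on $Z''\setminus0$.

Let $v\in Z'$ with $|v|_\rho=1$. A monomial $\xi^\alpha t^\gamma$ at which $\|v\|_{1,1}$ is attained has $|\alpha|\le N_1$. By the last two estimates in \eqref{eq:est}, it also has $|\gamma|\le N_3$. Reducing $Z'$ with respect to $\|\cdot\|_{1,1}$, we get
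\[
\dim Z'\le c\cdot\#\{(\alpha,\gamma):|\alpha|\le N_1,\ |\gamma|\le N_3\}.
\]

Now let $v\in Z''$ with $|v|_\rho=1$. Then $R^{N_1}\lesssim\|v\|_{R,1}$. A monomial at which $\|v\|_{R,1}$ is attained has $|\alpha|>N_1$, by the definition of $Z''$. It also satisfies
\[
(R_0/R)^{|\alpha|}\|v\|_{R,1}\le\|v\|_{R_0,1},\qquad R_0^{|\gamma|}\|v\|_{R,1}\le\|v\|_{R_0,R_0}.
\]
So \eqref{eq:est} gives $|\alpha|\le N_2$ and $|\gamma|\le N_3$ when $\delta$ is small.

For small $\delta$, \eqref{eq:est} also gives $\|\mathrm{pr}\,v\|_{R,1}<\|v\|_{R,1}$. Hence the reduction of $Z''$ with respect to $\|\cdot\|_{R,1}$ lies in the reduction of $\cM''_R$. The latter is a subspace of $\overline L_R^{\,c}$ of dimension at most $c-a$, where $\overline L_R$ is the residue field of $L_R$. Projection to some set of $c-a$ coordinates is injective on it. Therefore
\[
\dim Z''\le(c-a)\cdot\#\{(\alpha,\gamma):N_1<|\alpha|\le N_2,\ |\gamma|\le N_3\}.
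\]

\smallskip\noindent\emph{Step 4: limits.}
Compare these two bounds with \eqref{eq:large}. Let $N\to\infty$, then $\delta\to0$, then $M\to\infty$, and then $R\to1$, so that $\tau\to1$. The result is
\[
(1+\epsilon)^jc\le c+(c-a)\bigl((1+\sigma\epsilon)^n-1\bigr).
\]
Letting $\epsilon\to0$ gives $jc\le n\sigma(c-a)$.
\end{proof}

\section{Bounds for varieties and exponential sums}\label{sec:bounds}

For a closed subset $X\subsetneq\PP^n$ put $\cP_j(X)=\pH^{n-j}(\overline{\mathbb Q}_{\ell,X})$. This vanishes unless $1\le j\le n$. By (P1) it also vanishes for $j>r$ if $X$ is defined by $r$ equations. Restriction to a general linear subspace commutes with perverse cohomology, so $\cP_j(X)_m=\cP_j(X\cap\PP^m)$.

\subsection{The twisted inequality}

Keep $e$ and $\sigma$ as above, and define
\[
w_1=1,\qquad w_{j+1}=\frac{j}{n\sigma-j}\,w_j\quad(1\le j<n).
\]
As $e\to\infty$ we have $\sigma\to1$ and $w_j\to\binom{n-1}{j-1}^{-1}$.

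\begin{proposition}\label{prop:twisted}
If $X\subsetneq\PP^n$ is defined by forms of degree at most $d$, then
\[
\sum_{j=1}^nw_j\tw(\cP_j(X))\le(d+e)^n .
\]
\end{proposition}

\begin{proof}
After multiplying by monomials, we may assume that $X$ is defined by forms $F_0,\dots,F_m$ of degree exactly $d$. Let $\Lambda$ be the space of forms of degree $d+1$ spanned by the products of the $F_i$ with linear forms. Let $X_1\supset X_2\supset\cdots\supset X$, where $X_j$ is the zero locus of $j$ general members of $\Lambda$. Then $\dim(X_j\setminus X)\le n-j$.

For $Z\subset\PP^n$ locally closed, write $\HH^i[Z]=\HH^i_c(Z\cap\A^n;\Lp(P))$, with $(x_0,P)$ general. By \eqref{eq:tw}, this vanishes for $i>\dim Z$. Let $a_j$ and $c_j$ be the values, for general choices, of
\[
\dim\HH^{n-j}[X_j]\qquad\text{and}\qquad\dim\HH^{n-j}[X_j\setminus X_{j+1}],
\]
and put $a_{n+1}=0$. The vanishing just noted and (P1) give an exact sequence
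\[
0\to\HH^{n-j-1}[X_{j+1}]\to\HH^{n-j}[X_j\setminus X_{j+1}]\to\HH^{n-j}[X_j]\to\HH^{n-j}[X_{j+1}]\to0 .
\]
The last group equals $\HH^{n-j}[X]$, because $\dim(X_{j+1}\setminus X)<n-j$. Thus
\begin{equation}\label{eq:exact}
\tw(\cP_j(X))=a_j-(c_j-a_{j+1}).
\end{equation}
We will show that
\begin{equation}\label{eq:local}
c_j-a_{j+1}\ge\frac{j}{n\sigma}c_j\qquad(1\le j<n).
\end{equation}

Grant this for now. Then $c_j-a_{j+1}\ge\frac{j}{n\sigma-j}a_{j+1}$. So \eqref{eq:exact} gives $w_j\tw(\cP_j(X))\le w_ja_j-w_{j+1}a_{j+1}$ for $j<n$, and $\tw(\cP_n(X))\le a_n$. The sum in the proposition is therefore at most $a_1$. For a hypersurface of degree $d+1$ and a polynomial of degree $e$, \cite[Theorem 5.3.2]{WZ} gives
\[
a_1\le(d+1)\sum_{i=0}^{n-1}d^i(e-1)^{n-1-i}\le(d+e)^n .
\]

It remains to prove \eqref{eq:local}. We first construct a transverse family. Let $Q=\PP^n\times\PP^m$. Let $\mathcal K$ be the extension by zero of the constant sheaf on the graph of $(F_0:\dots:F_m)$ over $\PP^n\setminus X$. Take general sections $g_0,\dots,g_j$ of the very ample bundle $\mathcal O(1,1)$. On the graph they restrict to general members $f_0,\dots,f_j$ of $\Lambda$. Put
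\[
\mathcal Q=\{g_i=t_ig_0\ \text{ for }1\le i\le j\}\subset Q\times\A^j,\qquad
\mathcal Q'=\{g_0=\dots=g_j=0\}\times\A^j .
\]

Say that a complex on $Q\times\A^j$ or on $\PP^n\times\A^j$ is \emph{good} if, over some neighborhood of $t=0$, its singular support contains no nonzero covector pulled back from $\A^j$. The pullback of $\mathcal K$ to $\mathcal Q'$ is good, since it is constant in $t$.

By (S4), no nontrivial combination of $dg_1,\dots,dg_j$ lies in $\Sing(\mathcal K)$ along $g_1=\dots=g_j=0$. So near $t=0$ the variety $\mathcal Q$ is smooth and $\mathcal Q\to Q$ is transversal. By (S1) and (S2), a covector at $t=0$ in the singular support of $\mathcal K|_{\mathcal Q}$ has the form
\[
\Bigl(\eta+\sum\lambda_i\,dg_i,\ -g_0\sum\lambda_i\,dt_i\Bigr),\qquad\eta\in\Sing(\mathcal K).
\]
If its first component is zero, then $\lambda=0$ and the covector is zero. Since $Q$ is proper, $\mathcal K|_{\mathcal Q}$ is good. Hence so is the extension by zero of $\mathcal K|_{\mathcal Q\setminus\mathcal Q'}$. By (S2), so is its direct image $\cN$ on $\PP^n\times\A^j$.

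The complex $\cN$ is the extension by zero of the constant sheaf on the graph of
\[
\phi=(f_1/f_0,\dots,f_j/f_0)\colon\{f_0\ne0\}\to\A^j .
\]
This graph is affine and smooth, so $\cN[n]$ is perverse. Since $\dim\Sing(\cN)\le n+j$, its fiber over a general $t$ has dimension at most $n$. Apply (S4) to the closure of the image of this fiber in $T^*\PP^n$. As $\cN$ is good, a general $(x_0,P)$ is transverse to $\cN$ at this $t$. By properness it is transverse over a dense open set $T\subset\A^j$.

By Proposition~\ref{prop:transverse}(i), $\FT(\cN)$ is a lisse sheaf $\cH$ in degree $n-j$ on $\A^n\times T$. Its rank is $c_j$, because the forms $f_1-t_1f_0,\dots,f_j-t_jf_0,f_0$ are again general. Let $\mathcal A$ be the cohomology sheaf in degree $n-j-1$ of the transform $\FT$ of the constant sheaf on $\{f_0=\dots=f_j=0\}$. It is lisse of rank $a_{j+1}$. The boundary map of excision is a morphism $\mathcal A\boxtimes\Ql\to\cH$, and it is injective on stalks by (P1).

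After shrinking $T$, there is a finite \'etale map $\nu\colon T\to\A^j$ \cite{K05}. The pair $(x_0,P)$ is transverse to $(1\times\nu)_*\cN$. So $(1\times\nu)_*\cH$ satisfies \eqref{eq:swan}, and it contains $\mathcal A\boxtimes\nu_*\Ql$. The set $Y=\phi^{-1}(T)\cap\A^n$ is an affine open subset of $\A^n$, hence principal. If it is empty, then $c_j=0$ and there is nothing to prove. Otherwise apply Theorem~\ref{thm:constant} to $\nu\circ\phi\colon Y\to\A^j$, over a finite field of definition of all the data. Dividing the conclusion by $\deg\nu$ gives \eqref{eq:local}.
\end{proof}

\subsection{Removing the twist}

A scaling argument turns Proposition~\ref{prop:twisted} into an inequality with no error term.

\begin{theorem}\label{thm:exact}
If $X\subsetneq\PP^n$ is defined by forms of degree at most $d$, then
\[
\sum_{j=1}^n\frac{\chiT(\cP_j(X))}{\binom{n-1}{j-1}}\le d^n .
\]
In particular, if $r$ equations suffice, then $\sum_j\chiT(\cP_j(X))\le b_{n,r}d^n$.
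\end{theorem}

\begin{proof}
Choose general homogeneous coordinates. For $N$ prime to $p$, let $\varphi\colon\PP^n\to\PP^n$ raise each coordinate to the $N$th power. The covectors killed by $\varphi^*$ are conormal to coordinate subspaces, so $\varphi$ is transversal for every $\cP_j(X)$ by (S4). Then (S1) gives $\varphi^*\cP_j(X)\simeq\varphi^!\cP_j(X)$. Since $\varphi$ is finite, this complex is perverse. It follows that $\cF=\varphi^*\cP_j(X)$ equals $\cP_j(\varphi^{-1}X)$.

Over each torus orbit $O$, the map $\varphi$ is a Galois cover of degree $N^{\dim O}$, which is prime to $p$. Euler characteristics are multiplicative in such covers \cite{Ill}. Hence, as $N\to\infty$,
\[
\chi(\PP^n;\cF)=N^n\chiT(\cP_j(X))+O(N^{n-1}).
\]
The set $\varphi^{-1}X$ is defined in degree at most $Nd$. Proposition~\ref{prop:twisted} in $\PP^m$ gives $h^0_m(\cF)\le\tw(\cF_m)=O(N^m)$. By Lemma~\ref{lem:katz},
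\[
\chi(\PP^n;\cF)=h^0_n(\cF)+O(N^{n-1})\le\tw(\cF)+O(N^{n-1}).
\]
Now apply Proposition~\ref{prop:twisted} to $\varphi^{-1}X$, divide by $N^n$, and let $N\to\infty$. We get $\sum_j w_j\chiT(\cP_j(X))\le d^n$. Finally let $e\to\infty$.

The last assertion holds because $\chiT\ge0$ and $\cP_j(X)=0$ for $j>r$.
\end{proof}

\subsection{Proofs of \ref*{thm:main}, \ref*{thm:lym} and \ref*{cor:other}}\label{sec:proofs}

Corollary~\ref{cor:other}(i) follows from the perverse spectral sequence, Lemma~\ref{lem:katz} and Theorem~\ref{thm:exact}:
\[
B(X,\ell)\le\sum_{m=1}^n\sum_j\chiT(\cP_j(X\cap\PP^m))\le\sum_{m=1}^nb_{m,r}d^m .
\]

Now let $V\subset\A^n$ be defined by $r$ polynomials of degree at most $d$. We may assume that one of them is nonconstant. Homogenize each in its own degree. This defines $X\subsetneq\PP^n$ with $V=X\setminus H_\infty$, and $X\cap H_\infty$ is a proper subset of the hyperplane at infinity $H_\infty$.

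\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $b_{m,r}\le b_{n,r}$ for $m\le n$, and $\binom nm\ge2$ for $0<m<n$. Hence
\[
B_c(V,\ell)\le B(X,\ell)+B(X\cap H_\infty,\ell)\le b_{n,r}\Bigl(d^n+2\sum_{m=1}^{n-1}d^m\Bigr)\le b_{n,r}(d+1)^n .
\]
The lower bound is \cite[Theorem 1.2.2]{WZ}, applied to complete intersections of codimension $\min\{r,\lfloor(n+1)/2\rfloor\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lym}]
Let $H$ be a general hyperplane. By excision and Corollary~\ref{cor:other}(i), the compactly supported Betti numbers of $V$ and of $X\setminus H$ differ by $O_n(d^{n-1})$. Consider the perverse spectral sequence for $X\setminus H$, whose terms have dimensions $h^i_n(\cP_j(X))$. By Lemma~\ref{lem:katz} and Theorem~\ref{thm:exact} in $\PP^{n-1}$, the terms with $i\ne0$ are $O_n(d^{n-1})$. The term with $i=0$ contributes to degree $n-j$ and is at most $\chiT(\cP_j(X))$. Theorem~\ref{thm:exact} in $\PP^n$ completes the proof.
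\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:other}(ii)]
Let $\iota\colon\A^n\to\PP^n$ be the inclusion. The sheaves $\mathcal G_j=R\iota_*\iota^*\cP_j(X)$ are perverse, and Lemma~\ref{lem:katz} gives
\[
B(V,\ell)\le\sum_{j,m}\chiT((\mathcal G_j)_m).
\]
The functors $R\iota_*$ and $\iota_!$ agree on Grothendieck groups \cite{La2}. So we may replace $\mathcal G_j$ by $\iota_!\iota^*\cP_j(X)$, which is a perverse cohomology sheaf of $\iota_!\overline{\mathbb Q}_{\ell,V}$.

The function $\chiT$ is additive and nonnegative. By excision, the terms with a given $m$ therefore sum to at most $b_{m,r}d^m$ plus the corresponding sum for $X\cap H_\infty\subset\PP^n$. The latter is $O_n(d^{m-1})$, by the inequality $\chiT\le C_n\sum h^0$ of Lemma~\ref{lem:katz} and by Theorem~\ref{thm:exact} applied inside $H_\infty$.
\end{proof}

\subsection{Proof of \ref*{thm:exp}}\label{sec:exp}

The lower bound follows from the complete intersection case \cite[Corollary 1.3.12]{WZ} in codimension $\max\{s,1\}$.

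For the upper bound, choose $d'\in\{d,d+1\}$ prime to $p$. Let $\mathcal S$ be the multiset of simple constituents of the perverse cohomology sheaves of $Rf_!\overline{\mathbb Q}_{\ell,V}$ on $\A^1$. Choose $\lambda\in k$ at which all of them are lisse. For a nontrivial character $\chi$ of $\mu_{d'}$, let $\mathcal L_\chi$ be the Kummer sheaf of $t-\lambda$, extended by zero.

Let $\mathcal G\in\mathcal S$. The complex $\mathcal G\otimes\mathcal L_\chi$ is perverse, and its compactly supported cohomology lies in degree $0$. Indeed, negative degrees vanish by Artin's theorem, and degree $1$ vanishes because the monodromy at $\lambda$ is a nontrivial scalar. By the Grothendieck--Ogg--Shafarevich formula, this cohomology has dimension $\chi_c(\mathcal G)+\operatorname{rank}\mathcal G$, where the rank is the generic one.

This number also bounds the total dimension of $\HH^*_c(\A^1;\mathcal G\otimes\Lp)$. If $\mathcal G=\Lp^{-1}[1]$, both are $1$. Otherwise that cohomology lies in degree $0$, and twisting by $\Lp$ increases the Swan conductor at infinity by at most the rank. Summing over $\mathcal S$ gives
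\[
\sum_i\dim\HH^i_c(V;\Lp(f))\le\sum_{\mathcal G\in\mathcal S}\dim\HH^0_c(\A^1;\mathcal G\otimes\mathcal L_\chi)=\sum_i\dim\HH^i_c(V;f^*\mathcal L_\chi).
\]
The right side is the dimension of the $\chi$-part of the compactly supported cohomology of
\[
V'=\{(x,z)\in V\times\A^1:z^{d'}=f(x)-\lambda\}.
\]
This variety is defined in $\A^{n+1}$ by $r+1$ equations of degree at most $d'$. There are $d'-1$ choices of $\chi$, and $b_{n+1,r+1}=\binom ns$. Theorem~\ref{thm:main} now gives
\[
\sum_i\dim\HH^i_c(V;\Lp(f))\le\frac{B_c(V',\ell)}{d'-1}\le\binom ns\frac{(d+2)^{n+1}}{d-1}.
\]
This proves Theorem~\ref{thm:exp}.\qed

\begin{thebibliography}{SGA}

\bibitem[AC18]{AC} T. Abe and D. Caro, \emph{Theory of weights in $p$-adic cohomology}, Amer. J. Math. \textbf{140} (2018).

\bibitem[AE19]{AE} T. Abe and H. Esnault, \emph{A Lefschetz theorem for overconvergent isocrystals with Frobenius structure}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019).

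\bibitem[AS87]{AS} A. Adolphson and S. Sperber, \emph{Newton polyhedra and the degree of the L-function associated to an exponential sum}, Invent. Math. \textbf{88} (1987).

\bibitem[Bar23]{Bar} O. Barrett, \emph{The singular support of an $\ell$-adic sheaf}, arXiv:2309.02587.

\bibitem[Bei16]{Bei} A. Beilinson, \emph{Constructible sheaves are holonomic}, Selecta Math. \textbf{22} (2016).

\bibitem[Ber72]{Ber} I. N. Bernstein, \emph{The analytic continuation of generalized functions with respect to a parameter}, Funct. Anal. Appl. \textbf{6} (1972).

\bibitem[CT12]{CT} D. Caro and N. Tsuzuki, \emph{Overholonomicity of overconvergent $F$-isocrystals over smooth varieties}, Ann. of Math. \textbf{176} (2012).

\bibitem[Del77]{SGA} P. Deligne, \emph{Cohomologie \'etale} (SGA $4\frac12$), Lecture Notes in Math. 569, Springer, 1977.

\bibitem[Gre89]{Green} M. Green, \emph{Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann}, Lecture Notes in Math. 1389, Springer, 1989.

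\bibitem[HT25]{HT} H. Hu and J.-B. Teyssier, \emph{Estimates for Betti numbers and relative Hermite--Minkowski theorem for perverse sheaves}, preprint, 2025.

\bibitem[Ill81]{Ill} L. Illusie, \emph{Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e (d'apr\`es P. Deligne)}, Ast\'erisque \textbf{82--83} (1981).

\bibitem[Kat01]{Katz} N. M. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. \textbf{7} (2001).

\bibitem[Ked04]{K04} K. S. Kedlaya, \emph{Full faithfulness for overconvergent $F$-isocrystals}, Geometric aspects of Dwork theory, de Gruyter, 2004.

\bibitem[Ked05]{K05} K. S. Kedlaya, \emph{More \'etale covers of affine spaces in positive characteristic}, J. Algebraic Geom. \textbf{14} (2005).

\bibitem[Ked06]{K06} K. S. Kedlaya, \emph{Fourier transforms and $p$-adic `Weil II'}, Compos. Math. \textbf{142} (2006).

\bibitem[Ked10]{K10} K. S. Kedlaya, \emph{$p$-adic differential equations}, Cambridge Univ. Press, 2010.

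\bibitem[Ked22]{K22} K. S. Kedlaya, \emph{\'Etale and crystalline companions, I}, \'Epijournal G\'eom. Alg\'ebrique \textbf{6} (2022), Art. 20.

\bibitem[Lau81a]{La1} G. Laumon, \emph{Semi-continuit\'e du conducteur de Swan (d'apr\`es P. Deligne)}, Ast\'erisque \textbf{82--83} (1981).

\bibitem[Lau81b]{La2} G. Laumon, \emph{Comparaison de caract\'eristiques d'Euler--Poincar\'e en cohomologie $\ell$-adique}, C. R. Acad. Sci. Paris \textbf{292} (1981).

\bibitem[NH04]{NH} C. Noot-Huyghe, \emph{Transformation de Fourier des $\mathcal D$-modules arithm\'etiques I}, Geometric aspects of Dwork theory, de Gruyter, 2004.

\bibitem[PZZ26]{PZZ} X. Pan, D. Zhang and X. Zhang, \emph{Asymptotic Betti bounds for hypersurfaces in a singular variety}, arXiv:2601.20179.

\bibitem[Sai17]{Saito} T. Saito, \emph{The characteristic cycle and the singular support of a constructible sheaf}, Invent. Math. \textbf{207} (2017).

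\bibitem[Shi11]{Shiho} A. Shiho, \emph{Cut-by-curves criterion for the log extendability of overconvergent isocrystals}, Math. Z. \textbf{269} (2011); arXiv:0906.4381.

\bibitem[WZ25]{WZ} D. Wan and D. Zhang, \emph{Betti number bounds for varieties and exponential sums}, arXiv:2501.12623. Numbering refers to the version of January 2025.

\bibitem[Zha25]{Zhang} D. Zhang, \emph{On sums of Betti numbers of affine varieties}, Finite Fields Appl. \textbf{103} (2025), 102583.

\end{thebibliography}

\end{document}
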